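\documentclass[12pt]{article}
\usepackage{geometry, amsmath, amssymb, amsthm, hyperref}

\title{Polynomial Dedekind domains and the cancellation problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Rem}[equation]{Remark}
\newtheorem{Ex}[equation]{Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\hC}{\widehat{C}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\MM}{\mathfrak{M}}

\begin{document}
\maketitle

\begin{abstract}
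We show that cancellation fails for Dedekind domains, settling a problem which goes back to Abhyankar, Eakin and Heinzer: both in characteristic zero and in every prime characteristic, there are infinitely many pairwise non-isomorphic PIDs $A$ whose polynomial rings $A[T]$ are all isomorphic. We also describe all pairs of non-isomorphic Dedekind domains which become isomorphic after adjoining finitely many variables. They are rings of integer-valued polynomials at two points of one complete semilocal ring, and a single variable is always enough. A Dedekind domain for which cancellation fails has a finitely generated class group and a residue field $L$ of characteristic $p>0$ with $[L:L^p]=\infty$. Conversely, every finitely generated abelian group is the class group of such a domain.

\medskip
{\small\noindent Keywords: Dedekind domain, Cancellation problem, Integer-valued polynomials, Class group.

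\noindent MSC Primary: 13B25, 13F05, 13F20, 14R10.}
\end{abstract}

\section{Introduction}

A commutative ring $A$ is \emph{invariant} if every isomorphism of polynomial rings $A[T_1,\ldots,T_n]\cong B[S_1,\ldots,S_n]$ forces $A\cong B$. It is \emph{strongly invariant} if every such isomorphism carries $A$ onto $B$. The cancellation problem asks which rings are invariant. Hochster \cite{Hoc} gave a domain which is not, and Danielewski \cite{Dan} found examples among smooth complex affine surfaces; see \cite{Gup} for a survey. In dimension one, Abhyankar, Eakin and Heinzer proved in \cite{AEH} that a domain of transcendence degree one over a field is invariant.

The same authors took up the problem for arbitrary Dedekind domains. They obtained a positive answer for those containing $\Q$, and they traced the remaining difficulty to intersections of a polynomial ring $K[X]$ with DVRs of $K(X)$. Whether every Dedekind domain is invariant was left open (see also \cite{EHcanc}). Eakin and Heinzer used intersections of this kind in \cite{EH} to produce non-Euclidean PIDs and to realize all finitely generated abelian groups as class groups. Strong invariance was studied further by Asanuma \cite{Asa74} and by Miyanishi and Nakai \cite{MN}. The later work on dimension one in \cite{CML, BHHV} concerns algebras over a field of transcendence degree, or Gelfand--Kirillov dimension, one. To our knowledge, no non-invariant Dedekind domain has been exhibited.

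More recently, Peruginelli \cite{Per} showed that a Dedekind domain between $\Z[X]$ and $\Q[X]$, whose residue fields of prime characteristic are finite, consists of the polynomials which are integer-valued at certain transcendental $p$-adic points (see \cite{CP} for further developments). Its class group, and its equality with another such ring, can then be read from the points. This is the idea on which the present paper rests: we write a Dedekind domain as
$$\Int_K(\alpha,O)=\{f\in K[X]\mid f(\alpha)\in O\},$$
where $O$ is a finite product of complete DVRs, and we move the point $\alpha$ while keeping $O$ fixed. In the setting of \cite{Per}, a ring determines its points up to finitely many conjugates. Over a sufficiently imperfect residue field, a polynomial which is integer-valued at $\alpha$ may instead be forced to be integer-valued on a fixed ball around $\alpha$. In that case, adjoining one variable erases almost all the information about $\alpha$.

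Here, we use this to show that even PIDs need not be invariant. The simplest example is the following. Let $V$ be the localization of $\Z[t_1,t_2,\ldots]$ at the prime ideal $(3)$, let $K$ be its quotient field and, for $N\geq1$, set
\begin{equation}\label{intro example}
A_N=V[X,u_1,u_2,\ldots]\subset K[X],\qquad u_1=\frac{X^2+1}{3^N},\qquad u_{i+1}=\frac{u_i^3-t_i}{3}.
\end{equation}
The rings $A_N$ are pairwise non-isomorphic PIDs, and the rings $A_N[T]$ are all isomorphic (Example \ref{example}). Since fields are strongly invariant, the dimension of this example is the least possible for a domain.

In section \ref{stable} we determine when two Dedekind domains have isomorphic polynomial rings. The notion of a \emph{thick} ring $O$ makes the above property of balls precise, and Theorem \ref{stable iso} produces the isomorphisms. Theorem \ref{classification} shows that there are no other examples; in particular, one variable is always enough. It follows that a Dedekind domain is invariant if its residue fields are perfect, or just of finite degree of imperfection (Corollary \ref{positive}). We end that section with a numerical invariant which distinguishes the rings $\Int_K(\alpha,O)$. In section \ref{construction} we construct infinite families of counterexamples with any prescribed finitely generated class group (Theorem \ref{existence}), and we characterize the DVRs $V$ for which a counterexample lies between $V[X]$ and $K[X]$.

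Several ingredients have earlier sources. Proposition \ref{reduction} is a version of the reduction in \cite{AEH}, which we prove in full. The change of variables in Theorem \ref{stable iso} is of a kind familiar from the study of stably polynomial algebras, as in \cite{Asa87}. The first equation in \eqref{intro example} is modelled on Danielewski's surfaces, and the others form a sequence of key polynomials in the sense of MacLane \cite{Mac}. We claim no priority for the weaker fact that a Dedekind domain other than $K[X]$ can fail to be \emph{strongly} invariant.

\subsection{Notation}\label{notation}

Rings are commutative with identity, and Dedekind domains are not fields. We write $A^{[n]}$ for a polynomial ring in $n$ variables over $A$. Two rings $A,B$ are \emph{stably isomorphic} if $A^{[n]}\cong B^{[n]}$ for some $n$. If $R=A^{[n]}$ is a domain, then $A$ is algebraically closed in $R$ and also \emph{factorially closed}: if $x,y\in R$ and $0\neq xy\in A$, then $x,y\in A$. In particular, $A$ contains the units of $R$.

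A field $L$ has \emph{infinite $p$-rank} if it has characteristic $p>0$ and $[L:L^p]=\infty$. Equivalently, $L$ contains an infinite $p$-independent sequence, or $\Omega_{L/\F_p}$ is infinite-dimensional. If an algebraic extension of $k$ has infinite $p$-rank, then so does $k$. Indeed, a finite $p$-independent set lies in a finite extension $k'$ of $k$, and $[k':k'^p]=[k:k^p]$.

We use the following notation throughout:
\begin{itemize}
\item[-] $V$ is a semilocal PID which is not a field, $K$ is its quotient field and $\pi$ generates its Jacobson radical. Thus $K=V[1/\pi]$.
\item[-] $O=O_1\times\cdots\times O_r$ is an \emph{admissible} $V$-algebra. This means that each $O_i$ is a complete DVR containing $V$ in which $\pi$ is not a unit, and that every maximal ideal of $V$ lies under the maximal ideal of some $O_i$. In particular, $O\cap K=V$.
\item[-] $\rr$ is the Jacobson radical of $O$, $L_i$ is the residue field of $O_i$, and $k_i\subseteq L_i$ is the residue field of $V$ below it.
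\item[-] $E=O[1/\pi]$ is the product of the quotient fields of the $O_i$, with the topology defined by the sets $\pi^mO$. The components of $\alpha\in E$ are denoted by $\alpha_i$.
\item[-] For $T=(T_1,\ldots,T_n)$, $O\langle T\rangle$ is the $\pi$-adic completion of $O[T]$, and $E\langle T\rangle=O\langle T\rangle[1/\pi]$.
\item[-] For $\alpha\in E$, $\Int_K(\alpha,O)=\{f\in K[X]\mid f(\alpha)\in O\}$.
\end{itemize}

Apart from standard commutative algebra, for which we refer to \cite{Gil, Mat}, we need only the following result.

\begin{Thm}\label{AEH}\cite[Theorem 3.3]{AEH}
Let $A$ be a domain of transcendence degree one over a subfield $K$ which is algebraically closed in $A$. If $A[T_1,\ldots,T_n]=B[S_1,\ldots,S_n]$ and $A\neq B$, then $A$ and $B$ are both polynomial rings in one variable over $K$.
\end{Thm}

\section{Stably isomorphic Dedekind domains}\label{stable}

We begin by adapting the representation of \cite[Theorem 2.17]{Per}, and the description of the class group in \cite{EH}, to a semilocal base with arbitrary residue fields.

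\begin{Def}
An element $\alpha\in E$ is a \emph{generator} for $O$ if each $\alpha_i$ is transcendental over $K$ and $K[\alpha]$ is dense in $E$.
\end{Def}

\begin{Prop}\label{representation}
Let $\alpha$ be a generator for $O$. Then $A=\Int_K(\alpha,O)$ is a Dedekind domain with $A\cap K=V$ and $A[1/\pi]=K[X]$. Evaluation at $\alpha$ identifies $O$ with the $\pi$-adic completion of $A$, and
$$\Pic(A)\cong E^\times/K^\times O^\times.$$
Conversely, let $A$ be a Dedekind domain with $A\cap K=V$ and $A[1/\pi]=K[X]$. Then its $\pi$-adic completion $O$ is admissible, the image $\alpha$ of $X$ in $E$ is a generator, and $A=\Int_K(\alpha,O)$.
\end{Prop}
\begin{proof}
The two equalities are clear. The map $A/\pi^mA\to O/\pi^mO$ is injective by the definition of $A$ and surjective by density. Hence $O$ is the completion of $A$, and the primes containing $\pi$ are maximal ideals $P_1,\ldots,P_r$, corresponding to the $O_i$.

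Any other non-zero prime has the form $qK[X]\cap A$ with $q$ irreducible. Since $q(\alpha)\in E^\times$, there is $h\in K[X]$ with $q(\alpha)h(\alpha)\in1+\pi O$. So this prime is contained in no $P_i$, and it is maximal. Thus $\dim A=1$. Moreover, $A$ is the intersection of $K[X]$ with finitely many DVRs of $K(X)$, so it is a Krull domain, hence a Dedekind domain.

As $A[1/\pi]$ is a PID with unit group $K^\times$, the class group is the free abelian group on the $P_i$ modulo the divisors of the elements of $K^\times$. This free group is $E^\times/O^\times$.

For the converse, $O$ is the product of the completions of $A$ at the maximal ideals containing $\pi$. It is admissible because non-units of $V$ remain non-units in $A$. The ring $A$ is dense in $O$ and embeds in each factor, so $\alpha$ is a generator. Finally, $A\cap\pi^mO=\pi^mA$ for all $m$, which gives $A=\Int_K(\alpha,O)$.
\end{proof}

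\begin{Rem}\label{intrinsic}
The units of $A=\Int_K(\alpha,O)$ are those of $V$. The subring which they generate lies between $\pi V$ and $V$. Hence it is not a field, and its quotient field is $K$. It follows that $A$ is not a polynomial ring over a field, and that $K$, $V=A\cap K$, $K[X]$ and $O$ depend only on the abstract ring $A$.
\end{Rem}

The next lemma is known (see the introduction of \cite{Per}); we include a proof for completeness.

\begin{Lem}\label{algebraic}
If $O$ has a generator, then each $L_i$ is algebraic over $k_i$.
\end{Lem}
\begin{proof}
Let $A$ and $P_i$ be as above, and let $f\in A\setminus P_i$. Choose $g\in A$ with $fg\in1+P_i$. We may assume that $fg\notin K$. Extend the valuation $v$ of $A_{P_i}$ to $\overline K(X)$. Its value group is then $v(\overline K^\times)\cong\Q$. Among the roots of $fg$ choose $a$ with $v(X-a)$ maximal, take $b\in\overline K$ with $v(b)=v(X-a)$, and set $z=(X-a)/b$.

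Let $a'$ be a root of $fg$. If $v(a-a')<v(b)$, then $X-a'$ is $a-a'$ times an element of residue $1$. Otherwise $X-a'=b(z+c)$ with $c\in\overline K$ and $v(c)\geq0$, and $v(z+c)=0$ by the choice of $a$. Since $v(f)=v(g)=0$, the residues $\bar f$ and $\bar g$ are polynomials in $\bar z$ over $\overline{k_i}$. If $\bar z$ is algebraic over $k_i$, so is $\bar f$. If it is not, the equality $\bar f\bar g=1$ forces $\bar f\in\overline{k_i}$.
\end{proof}

\subsection{Local case}

In this subsection $V$ and $O$ are fixed, and we compare the rings defined by different generators.

\begin{Def}
We say that $O$ is \emph{thick} if, for some $n\geq1$, there is a $V$-algebra homomorphism $\varphi\colon O\to O\langle T_1,\ldots,T_n\rangle$ such that $\varphi(x)$ has constant term $x$ for every $x\in O$, and such that no component $O\to O_i\langle T_1,\ldots,T_n\rangle$ of $\varphi$ has its image in $O_i$.

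A \emph{radius} of a generator $\alpha$ is a non-zero $c\in V$ such that $f(\alpha+cT)\in O[T]$ for every $f\in\Int_K(\alpha,O)$, where $T$ is a single variable.
\end{Def}

A non-zero multiple of a radius is a radius. So a generator which has a radius has one of the form $\pi^m$.

\begin{Lem}\label{radius}
A generator $\alpha$ has a radius if and only if $O$ is thick.
\end{Lem}
\begin{proof}
Let $A=\Int_K(\alpha,O)$. If $c$ is a radius, the map $f\mapsto f(\alpha+cT)$ from $A$ to $O[T]$ extends to the $\pi$-adic completions. The resulting map $\varphi$ has the required properties, since its extension to $E$ sends $\alpha$ to $\alpha+cT$.

Conversely, let $\varphi$ be given and extend it to a continuous map $E\to E\langle T\rangle$. Put $\delta=\varphi(\alpha)-\alpha$. Then $\delta$ has zero constant term, and $f(\alpha+\delta)=\varphi(f(\alpha))\in O\langle T\rangle$ for $f\in A$. Each component $\delta_i$ is non-zero; otherwise, by the density of $K[\alpha]$, the $i$-th component of $\varphi$ would take only constant values.

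Write $\delta_i=d_iz_i$, where $d_i\in\Frac(O_i)$ and $z_i\in O_i\langle T\rangle$ has non-zero reduction in $L_i[T]$. This reduction has no constant term, so it is transcendental over $L_i$. Hence, for a polynomial $H$ over $\Frac(O_i)$, we have $H(z_i)\in O_i\langle T\rangle$ only if all the coefficients of $H$ are in $O_i$. Therefore $f(\alpha_i+d_iZ)\in O_i[Z]$ for all $f\in A$. Any power of $\pi$ which lies in every $d_iO_i$ is a radius.
\end{proof}

Thickness is a strong condition on the residue fields.

\begin{Prop}\label{prank}
If $O$ is thick and has a generator, then each of the fields $L_i$ and $k_i$ has positive characteristic $p$ and infinite $p$-rank.
\end{Prop}
\begin{proof}
Let $\alpha$ be a generator with radius $c$, and let $A=\Int_K(\alpha,O)$. Fix $i$, write $L=L_i$ and $k=k_i=V/\pp$, and let $\varpi$ be a uniformizer of $O_i$. By Lemma \ref{algebraic}, $L/k$ is algebraic. So it is enough to show that $\Omega_{L/k}$ is infinite-dimensional. Suppose that it is not.

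Let $\Lambda=O_i\otimes_VA$, let $I$ be the kernel of the map $\Lambda\to O_i$ given by $x\otimes f\mapsto xf(\alpha_i)$, and consider the maximal ideal $\MM=\varpi\Lambda+I$. We have $I/\MM I\cong L\otimes_A\Omega_{A/V}$. This space has finite dimension, by the exact sequence
$$P_i/P_i^2\longrightarrow L\otimes_A\Omega_{A/V}\longrightarrow\Omega_{L/k}\longrightarrow0.$$
Choose $y_1,\ldots,y_m\in I$ which span it. Then $\varpi,y_1,\ldots,y_m$ span $\MM/\MM^2$, so $Z_j\mapsto y_j$ defines a surjection
$$O_i[[Z_1,\ldots,Z_m]]\longrightarrow\widehat\Lambda=\varprojlim\Lambda/\MM^n.$$

The ring $A/\pp A$ is Artinian with residue fields algebraic over $k$. Hence $\Lambda/\varpi\Lambda=L\otimes_kA/\pp A$ is integral over $L$, and each $y_j$ is a root modulo $\varpi\Lambda$ of a monic polynomial $q_j$ over $L$. So $\widehat\Lambda/\varpi\widehat\Lambda$ is a quotient of $L[[Z_1,\ldots,Z_m]]/(q_1(Z_1),\ldots,q_m(Z_m))$, which is finite-dimensional. Since $O_i$ is complete and $\widehat\Lambda$ is a Noetherian local ring, $\widehat\Lambda$ is a finite $O_i$-module \cite[Theorem 8.4]{Mat}.

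The homomorphism $\Lambda\to O_i[[T]]$, $x\otimes f\mapsto xf(\alpha_i+cT)$, sends $\MM$ into $(\varpi,T)$, so it extends to $\widehat\Lambda$. Its image is therefore integral over $O_i$. But the image contains $\pi^e(\alpha_i+cT)$ for large $e$, a contradiction.
\end{proof}

Suppose that $O$ is thick, and let $\alpha$ be a generator with radius $c$. Then $f'(\alpha)\in c^{-1}O$ whenever $f(\alpha)\in O$. So $f(\alpha)\mapsto f'(\alpha)$ extends to a continuous $K$-derivation $D_\alpha$ of $E$, and $D_\alpha(O)\subseteq c^{-1}O$. For a second generator $\beta$ we set
$$\frac{d\beta}{d\alpha}=D_\alpha(\beta).$$
The derivations $D_\alpha$ and $\frac{d\beta}{d\alpha}D_\beta$ agree on $K[\beta]$, so they are equal. In particular, $d\beta/d\alpha$ is a unit of $E$, with inverse $d\alpha/d\beta$.

The next theorem is the source of all our examples.

\begin{Thm}\label{stable iso}
Let $O$ be thick, and let $\alpha,\beta$ be generators such that $d\beta/d\alpha\in K^\times O^\times$. Then $\Int_K(\alpha,O)^{[1]}\cong\Int_K(\beta,O)^{[1]}$ as $V$-algebras.
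\end{Thm}
\begin{proof}
Let $A=\Int_K(\alpha,O)\subset K[X]$ and $B=\Int_K(\beta,O)\subset K[Y]$. Multiplying $\alpha$ by an element of $K^\times$ does not change $A$ up to $V$-isomorphism. So we may assume that $D_\beta(\alpha)\in O^\times$.

Choose $m\geq1$ such that $\pi^m$ is a radius of $\beta$ and $\pi^m\alpha\in O$, and set $c=\pi^{3m+1}$. By density, there are $g\in K[X]$ and $h\in K[Y]$ with
$$g(\alpha)\in\beta+cO,\qquad h(\beta)\in\alpha+cO.$$
Write $h(\beta+Z)=\sum_jh_jZ^j$. Since $\pi^mh\in B$, we have $h_j\in\pi^{-(j+1)m}O$. Also $h_1=D_\beta(h(\beta))\in D_\beta(\alpha)+c\pi^{-m}O$. Therefore
\begin{equation}\label{estimates}
h_1\in O^\times,\qquad h_jc^{j-1}\in\pi O\quad\text{for }j\geq2.
\end{equation}

In $K[X,T]$ we now set
$$Y=g(X)+cT,\qquad S=\frac{h(Y)-X}{c}.$$
Then $K[X,T]=K[X,Y]=K[Y,S]$, and we regard $B[S]$ as a subring of $K[X,T]$. We claim that $B[S]=A[T]$.

Note that $A[T]$ consists of the $P\in K[X,T]$ with $P(\alpha,T)\in O[T]$. We have $Y(\alpha,T)=\beta+cZ$, where $Z=T+(g(\alpha)-\beta)/c\in O[T]$. Since $c/\pi$ is a radius of $\beta$, every $f\in B$ satisfies
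$$f(\beta+cZ)\in f(\beta)+\pi O[T].$$
Moreover, by \eqref{estimates},
$$S(\alpha,T)=\frac{h(\beta)-\alpha}{c}+h_1Z+\sum_{j\geq2}h_jc^{j-1}Z^j\in s_0+h_1T+\pi O[T]$$
for some $s_0\in O$. Hence $B[S]\subseteq A[T]$.

Modulo $\pi$, this inclusion becomes the homomorphism of $O/\pi O$-algebras $(O/\pi O)[S]\to(O/\pi O)[T]$ with $S\mapsto s_0+h_1T$, which is bijective. Thus $B[S]\cap\pi A[T]=\pi B[S]$. As both rings become $K[X,T]$ when $\pi$ is inverted, they are equal.
\end{proof}

\subsection{Global case}

We now start from an arbitrary Dedekind domain and show that Theorem \ref{stable iso} accounts for every failure of cancellation. The first task is to find the field $K$.

\begin{Lem}\label{subfields}
Let $D$ be a finitely generated domain over a field $F$, and let $D'$ be a domain which is integral over $D$. Then every element of a subfield of $D'$ is algebraic over $F$.
\end{Lem}
\begin{proof}
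Suppose that $x$ lies in a subfield of $D'$ and is transcendental over $F$. By generic freeness, $D[x][1/h]$ is free over $F[x][1/h]$ for some non-zero $h\in F[x]$. There are infinitely many monic irreducible polynomials over the prime field, so one of them, say $q$, is coprime to $h$. Then $q(x)$ is not a unit in $D[x]$, and hence not in the integral extension $D'$. But $q(x)$ is a non-zero element of a subfield of $D'$.
\end{proof}

\begin{Prop}\label{reduction}
Let $A$ be a Dedekind domain, and suppose that
$$R=A[T_1,\ldots,T_n]=B[S_1,\ldots,S_n]$$
with $B\neq A$. Then $B$ is a Dedekind domain, and one of the following holds:
\begin{itemize}
\item[i)] $A$ and $B$ are polynomial rings in one variable over the same field.
\item[ii)] There is a semilocal PID $V$, with $K$ and $\pi$ as in \S\ref{notation}, such that $A\cap K=B\cap K=V$, $A[1/\pi]=K[X]$ and $B[1/\pi]=K[Y]$ for some $X,Y$.
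\end{itemize}
\end{Prop}
\begin{proof}
The ring $R$ is a Noetherian integrally closed domain of dimension $n+1$, so $B$ is a Dedekind domain. Neither of $A,B$ contains the other, because $R$ has transcendence degree $n$ over both and both are algebraically closed in $R$.

The ring $B$ has infinitely many maximal ideals. Otherwise, take $b\neq0$ in its Jacobson radical. For $x\in B$ the element $1+bx$ is a unit, so $bx\in A$, and $x\in A$ by factorial closedness. This would give $B\subseteq A$.

Let $Q$ be a maximal ideal of $B$ such that $P=QR\cap A\neq0$. Then $PR\subseteq QR$ are primes of height one, so they are equal. Comparing the units of $R/QR=(A/P)[T]=(B/Q)[S]$, we get
\begin{equation}\label{same residue}
A/P=B/Q\quad\text{inside }R/QR.
\end{equation}
Hence, if an element of $A$ is written as a polynomial in $S$, the coefficients of its non-constant monomials lie in $Q$. Since $A\not\subseteq B$, this happens for only finitely many $Q$. So we can fix a maximal ideal $Q$ of $B$ with $QR\cap A=0$.

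Set $L=B/Q$, $D=R/QR=L[S]$ and $F=\Frac(A)$. Then $A\subseteq D$, and $F\otimes_AD=F[T]/QF[T]$ is a finitely generated $F$-domain of dimension $n-1$. By Lemma \ref{subfields}, $L$ is algebraic over $F$. As $\Frac(D)$ has transcendence degree $n$ over $L$ and $n-1$ over $F$, the compositum $FL$ has transcendence degree one over $L$.

By Noether normalization, there is a non-zero $a\in A$ such that $D[1/a]$ is finite over a polynomial ring $A[1/a][z_1,\ldots,z_{n-1}]$. The minimal polynomial over $F$ of an element of $L$ stays irreducible over $F(z_1,\ldots,z_{n-1})$. By normality, its coefficients lie in $A[1/a][z_1,\ldots,z_{n-1}]\cap F=A[1/a]$. So, for every $F$-embedding $\sigma$ of $FL$ in an algebraic closure of $\Frac(D)$, the field $\sigma(L)$ is integral over $A[1/a]$, and therefore over $D[1/a]$. The latter ring is finitely generated over $L$. By Lemma \ref{subfields} again, $\sigma(L)$ is algebraic over $L$.

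It follows that the coefficients of all these minimal polynomials belong to the field
$$K=\{x\in F\mid x\text{ is algebraic over }L\}.$$
Thus $KL$ is algebraic over both $K$ and $L$, and $F$ has transcendence degree one over $K$. Clearly, $K$ is algebraically closed in $F$. The elements of $K$ are integral over $L$, hence over $A[1/a]$, so $K\subseteq A[1/a]$.

Consequently, $V=A\cap K$ is the intersection of $K$ with the finitely many DVRs $A_P$ such that $a\in P$. So either $V=K$, or $V$ is a semilocal PID with quotient field $K$. In both cases $V\subseteq B$: in the first because $B$ contains the units of $R$, and in the second because $1+\pi V$ consists of units and $B$ is factorially closed.

We now invert the non-zero elements of $V$ and obtain $A_K[T]=B_K[S]$. Here $A_K\neq B_K$, again by factorial closedness. Theorem \ref{AEH} gives $A_K=K[X]$ and $B_K=K[Y]$. If $V=K$, we are in case i). Otherwise we are in case ii), where $B\cap K=V$ because $A$ is factorially closed.
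\end{proof}

\begin{Prop}\label{necessity}
In case ii) of Proposition \ref{reduction}, write $A=\Int_K(\alpha,O)$ as in Proposition \ref{representation}. Then $O$ is thick, and $B=\Int_K(\beta,O)\subset K[Y]$ for a generator $\beta$ with $d\beta/d\alpha\in K^\times O^\times$.
\end{Prop}
\begin{proof}
Let $P_1,\ldots,P_r$ be the maximal ideals of $A$ containing $\pi$. By considering the minimal primes of $\pi R$, we can number the maximal ideals $Q_i$ of $B$ containing $\pi$ so that $P_iR=Q_iR$. Let $\psi\colon B\to A$ be the restriction of the map $R\to A$ which sets $T=0$. Then $\psi(Q_i)A=P_i$, and $\psi$ induces an isomorphism $B/Q_i\to A/P_i$ by \eqref{same residue}. Hence $\psi$ identifies the $\pi$-adic completion of $B$ with $O$.

We regard $Y$ and the $S_k$ as polynomials in $K[X,T]$. By Proposition \ref{representation}, $\beta=Y(\alpha,0)$ is a generator and $B=\Int_K(\beta,O)$.

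On completions, the inclusion $B\subset A[T]$ gives a map $\varphi\colon O\to O\langle T\rangle$ such that $\varphi(x)$ has constant term $x$, and whose extension to $E$ sends $\beta$ to $Y(\alpha,T)$. We have $Y\notin K[X]$, since $B\not\subseteq A$. As $\alpha_i$ is transcendental over $K$, no component of $Y(\alpha,T)$ is constant. So $O$ is thick.

Since $K[X,T]=K[Y,S]$, the Jacobian determinant of $(Y,S)$ with respect to $(X,T)$ belongs to $K^\times$. We write the value of the Jacobian matrix at $(\alpha,0)$ as
$$\begin{pmatrix}\eta&y\\ s&M\end{pmatrix},\qquad y_j=\frac{\partial Y}{\partial T_j}(\alpha,0),\quad s_k=\frac{\partial S_k}{\partial X}(\alpha,0),\quad M_{kj}=\frac{\partial S_k}{\partial T_j}(\alpha,0).$$
Here $\eta=D_\alpha(Y(\alpha,0))=d\beta/d\alpha$, and $s_k=D_\alpha(S_k(\alpha,0))\in D_\alpha(O)$. The matrix $M$ has entries in $O$. It is invertible over $O$, because $L_i[T]=L_i[S]$ for every $i$.

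By \eqref{same residue}, each $f\in B$ is constant in $T$ modulo every $P_i$. So the coefficient of $T_j$ in $f(Y(\alpha,T))$, which is $y_jf'(\beta)$, lies in $\rr$. By continuity, $y_jD_\beta(O)\subseteq\rr$. Since $D_\alpha=\eta D_\beta$, we get $y_js_k\in\eta\rr$ for all $j,k$. The Jacobian determinant is therefore
$$\det(M)\,(\eta-yM^{-1}s)\in\eta\,O^\times,$$
which proves that $\eta\in K^\times O^\times$.
\end{proof}

We can now describe all the failures of cancellation.

\begin{Thm}\label{classification}
Let $A$ be a Dedekind domain, and let $B$ be a ring which is not isomorphic to $A$. The following conditions are equivalent:
\begin{itemize}
\item[i)] $A^{[n]}\cong B^{[n]}$ for some $n\geq1$.
\item[ii)] $A^{[1]}\cong B^{[1]}$.
\item[iii)] There are a semilocal PID $V$, a thick admissible $V$-algebra $O$, and generators $\alpha,\beta$ with $d\beta/d\alpha\in K^\times O^\times$, such that $A\cong\Int_K(\alpha,O)$ and $B\cong\Int_K(\beta,O)$.
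\end{itemize}
Moreover, $A$ fails to be strongly invariant if and only if it is a polynomial ring over a field or it is isomorphic to $\Int_K(\alpha,O)$, for some thick $O$ and some generator $\alpha$.
\end{Thm}
\begin{proof}
Propositions \ref{reduction} and \ref{necessity} show that i) implies iii), and they give the ``only if'' part of the last claim. Theorem \ref{stable iso} shows that iii) implies ii), and ii) trivially implies i).

Finally, let $A=\Int_K(\alpha,O)$ where $\alpha$ has a radius $c$, or let $A=K[X]$ and $c=1$. Then $X\mapsto X+cT$, $T\mapsto T$ defines an automorphism of $A[T]$ which does not preserve $A$.
\end{proof}

If $A$ is a PID, then $E^\times=K^\times O^\times$ by Proposition \ref{representation}, so the condition on the derivative is automatic. Thus, for a PID $\Int_K(\alpha,O)$ with $O$ thick, the stably isomorphic rings are exactly the $\Int_K(\beta,O)$, where $\beta$ runs over all the generators for $O$.

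\begin{Cor}\label{positive}
A Dedekind domain $A$ is strongly invariant or a polynomial ring over a field, and hence it is invariant, in each of the following cases:
\begin{itemize}
\item[i)] Every residue field $L$ of $A$ of positive characteristic $p$ satisfies $[L:L^p]<\infty$.
\item[ii)] The class group of $A$ is not finitely generated.
\item[iii)] $\Z[X]\subset A\subseteq\Q[X]$.
\end{itemize}
\end{Cor}
\begin{proof}
Polynomial rings in one variable over a field are invariant by Theorem \ref{AEH}. If the conclusion fails, then $A\cong\Int_K(\alpha,O)$ with $O$ thick, by Theorem \ref{classification}. This contradicts Proposition \ref{prank} in case i) and Proposition \ref{representation} in case ii). In case iii), Remark \ref{intrinsic} gives $K=\Q$. So the residue fields of $V$ are finite, contrary to Proposition \ref{prank}.
\end{proof}

\subsection{Isomorphisms of rings of integer-valued polynomials}

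To distinguish the rings themselves we use their characteristic ideals, a classical tool for integer-valued polynomials \cite[Chapter II]{CaCh}.

Let $O$ be thick, let $\alpha$ be a generator, and put $A=\Int_K(\alpha,O)$. For $d\geq1$, let $J_d(A)$ be the set of coefficients of $X^d$ in the elements of $A$ of degree at most $d$. It is a non-zero $V$-submodule of $K$. If $c$ is a radius of $\alpha$, then $c^dJ_d(A)\subseteq O\cap K=V$. So $J_d(A)$ is a fractional ideal of $V$. For a fractional ideal $J=\prod\pp^{n_\pp}$ we write $\deg J=\sum n_\pp$, and we define
$$\lambda_d(A)=d\cdot\deg J_1(A)-\deg J_d(A).$$

\begin{Lem}\label{invariant}
Let $O$ be thick, and let $\alpha,\beta$ be generators. If $A=\Int_K(\alpha,O)$ and $B=\Int_K(\beta,O)$ are isomorphic as rings, then $\lambda_d(A)=\lambda_d(B)$ for every $d\geq1$.
\end{Lem}
\begin{proof}
By Remark \ref{intrinsic}, an isomorphism $\tau\colon A\to B$ maps $V$ onto $V$ and extends to an automorphism of $K[X]$ which maps $K$ onto $K$. Hence $\tau(X)=aX+b$ with $a\in K^\times$ and $b\in K$, so that $J_d(B)=a^d\tau(J_d(A))$. Since $\tau$ permutes the maximal ideals of $V$, we get $\deg J_d(B)=\deg J_d(A)+d\cdot\deg(aV)$ for all $d$. The claim follows.
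\end{proof}

\section{Construction of non-invariant Dedekind domains with prescribed class group}\label{construction}

In this section $V$ has maximal ideals $\pp_0,\ldots,\pp_s$, and all the fields $V/\pp_j$ have the same characteristic $p>0$ and infinite $p$-rank.

Such rings exist for every $p$ and $s$, both in characteristic $0$ and in characteristic $p$. For $s=0$, take $V_0=\Z[t_0,t_1,\ldots]_{(p)}$ or $V_0=\F_p(t_0,t_1,\ldots)[z]_{(z)}$. For general $s$, let $\varpi$ be a uniformizer of $V_0$ and intersect the $s+1$ DVRs $V_0[Z/\varpi^j]_{(\varpi)}$, $0\leq j\leq s$.

By the Chinese remainder theorem, we can choose $t_0,t_1,\ldots\in V$ whose images are $p$-independent in every $V/\pp_j$. In the polynomial ring $K[U]$ we set
$$u_1=U,\qquad u_{i+1}=\frac{u_i^p-t_i}{\pi},\qquad C=V[u_1,u_2,\ldots].$$
Let $\hC$ be the $\pi$-adic completion of $C$, and let $u\in\hC$ be the image of $U$.

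\begin{Lem}\label{tower}
The monomials $\prod_iu_i^{a_i}$ with $0\leq a_i<p$ form a $V$-basis of $C$. We have $\hC=\hC_0\times\cdots\times\hC_s$, where $\hC_j$ is a complete DVR with uniformizer $\pi$ and residue field $(V/\pp_j)(t_1^{1/p},t_2^{1/p},\ldots)$. Moreover, $u$ is a generator for $\hC$, $C=\Int_K(u,\hC)$, and $\pi$ is a radius of $u$.
\end{Lem}
\begin{proof}
The monomials have distinct degrees in $U$, so they are linearly independent. They span $C$, because replacing $u_i^p$ with $t_i+\pi u_{i+1}$ lowers the total degree of a monomial in the $u_i$. It follows that
$$C/\pi C\cong\prod_{j=0}^s(V/\pp_j)[x_1,x_2,\ldots]/(x_1^p-t_1,x_2^p-t_2,\ldots).$$
By $p$-independence, the factors are the fields in the statement.

Since $C$ is free over $V$, the ring $\hC$ is the product of the $\pp_j$-adic completions $\hC_j$ of $C$, and $C$ embeds in each of them. Each $\hC_j$ is a complete local ring whose maximal ideal is generated by the non-zerodivisor $\pi$, so it is a DVR. As $C[1/\pi]=K[U]$ and $C\cap\pi^m\hC=\pi^mC$, the element $u$ is a generator and $C=\Int_K(u,\hC)$.

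For the last claim, we show that $u_i(U+\pi T)\in u_i+\pi C[T]$ for all $i$. This is clear for $i=1$. If $u_i(U+\pi T)=u_i+\pi\delta$ with $\delta\in C[T]$, then
$$u_{i+1}(U+\pi T)-u_{i+1}=\frac{(u_i+\pi\delta)^p-u_i^p}{\pi}\in pC[T]+\pi^{p-1}C[T]\subseteq\pi C[T],$$
because $p\in\pi V$.
\end{proof}

By Lemma \ref{radius} and its proof, we have a homomorphism
\begin{equation}\label{deformation}
\varphi\colon\hC\to\hC\langle T\rangle,\qquad\varphi(u)=u+\pi T,
\end{equation}
which shows that $\hC$ is thick. Our examples are defined by generators for a finite extension of $\hC$ which converge to an element algebraic over $K$.

\begin{Thm}\label{existence}
Let $G=\Z^m\oplus\Z/n_1\Z\oplus\cdots\oplus\Z/n_s\Z$, where $m,s\geq0$ and $n_j\geq2$, and let $V$ be as above. Then there are infinitely many pairwise non-isomorphic Dedekind domains between $V[X]$ and $K[X]$, each with class group $G$, whose polynomial rings in one variable are all isomorphic as $V$-algebras.
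\end{Thm}
\begin{proof}
We set $H_j=X^{n_j}+\pi X+\pi$ for $1\leq j\leq s$, and
$$H_0=\begin{cases}X^p+\pi X-t_0&\text{if }m=0,\\ X(X-\pi)\cdots(X-\pi^m)&\text{if }m\geq1.\end{cases}$$
For $j\geq1$, $H_j$ is an Eisenstein polynomial over $\hC_j$. If $m=0$, the reduction of $H_0$ is irreducible over the residue field of $\hC_0$, by $p$-independence. These irreducible polynomials have non-zero derivatives. So in all cases $H_0,\ldots,H_s$ are monic separable polynomials in $V[X]$ of degree at least $2$.

Let
$$E^{(j)}=\hC_j[1/\pi][X]/(H_j),\qquad E=E^{(0)}\times\cdots\times E^{(s)},$$
let $\theta\in E$ be the class of $X$, and let $O$ be the integral closure of $\hC$ in $E$. Then $O$ is finite over $\hC$, it is admissible, and $E=O[1/\pi]$. Over $\pp_0$ it has $m+1$ factors, each with uniformizer $\pi$. Over $\pp_j$, for $j\geq1$, it has one factor, of ramification index $n_j$. Hence
\begin{equation}\label{class group}
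E^\times/K^\times O^\times\cong\Z^{m+1}/\langle(1,\ldots,1)\rangle\oplus\bigoplus_{j=1}^s\Z/n_j\Z\cong G.
\end{equation}

The map \eqref{deformation} preserves the factors $\hC_j$ and fixes the coefficients of the $H_j$. So it extends to $\varphi\colon E\to E\langle T\rangle$ with $\varphi(\theta)=\theta$, and $\varphi(x)$ has constant term $x$ for every $x\in E$. The elements of $\varphi(O)$ are integral over $O\langle T\rangle$. Hence they have non-negative Gauss valuation in each component, that is, they lie in $O\langle T\rangle$. As $\varphi(u)=u+\pi T$, the ring $O$ is thick.

Let $H\in V[X]$ be the monic least common multiple of the $H_j$, and let $d=\deg H$. Then $H$ is separable and $H(\theta)=0$, so $H'(\theta)\in E^\times$. By Hensel's lemma, for all large $N$ there is $\alpha_N\in O$ such that
\begin{equation}\label{points}
H(\alpha_N)=\pi^Nu,\qquad\lim_{N\to\infty}\alpha_N=\theta.
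\end{equation}
Let $\ell\colon E\to\hC[1/\pi]$ be the continuous $\hC[1/\pi]$-linear map which takes, in each $E^{(j)}$, the coefficient of $\theta$ in the basis $1,\theta,\ldots,\theta^{\deg H_j-1}$. Thus $\ell(1)=0$ and $\ell(\theta)=1$. By continuity, the following hold for all large $N$, and we consider only such $N$ from now on:
\begin{itemize}
\item[-] $1,\alpha_N,\ldots,\alpha_N^{\deg H_j-1}$ is a basis of $E^{(j)}$ over $\hC_j[1/\pi]$, for each $j$;
\item[-] $H'(\alpha_N)\in H'(\theta)O^\times$;
\item[-] $\ell(\alpha_N)\in\hC^\times$.
\end{itemize}

By \eqref{points}, $K[\alpha_N]$ contains $K[u]$. So the components of $\alpha_N$ are transcendental over $K$, and the closure of $K[\alpha_N]$ contains $\hC[1/\pi]$. By the first property, this closure is $E$. Thus $\alpha_N$ is a generator. By Proposition \ref{representation} and \eqref{class group}, $A_N=\Int_K(\alpha_N,O)$ is a Dedekind domain with class group $G$. It contains $V[X]$ because $\alpha_N\in O$.

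Applying $D_{\alpha_M}$ to the equality $H(\alpha_N)=\pi^{N-M}H(\alpha_M)$ and using the second property, we obtain
$$\frac{d\alpha_N}{d\alpha_M}=\pi^{N-M}\frac{H'(\alpha_M)}{H'(\alpha_N)}\in K^\times O^\times.$$
Hence $A_N^{[1]}\cong A_M^{[1]}$ as $V$-algebras, by Theorem \ref{stable iso}.

It remains to separate the rings $A_N$. Since $\pi^{-N}H\in A_N$, we have $\deg J_d(A_N)\leq-(s+1)N$. Choose $e\geq0$, independent of $N$, with $\ell(O)\subseteq\pi^{-e}\hC$. If $aX+b\in A_N$, then $a\,\ell(\alpha_N)\in\pi^{-e}\hC$, so $a\in\pi^{-e}V$ by the third property. Thus $\deg J_1(A_N)\geq-(s+1)e$, and
$$\lambda_d(A_N)\geq(s+1)(N-de).$$
The integers $\lambda_d(A_N)$ are therefore unbounded. By Lemma \ref{invariant}, the $A_N$ fall into infinitely many isomorphism classes.
\end{proof}

For $m=s=0$ the theorem gives PIDs. Together with section \ref{stable}, it shows that our restrictions on the class group and on the residue fields are sharp.

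\begin{Cor}\label{sharp}
\begin{itemize}
\item[i)] An abelian group is the class group of a non-invariant Dedekind domain if and only if it is finitely generated.
\item[ii)] Let $V$ be any DVR, with quotient field $K$ and residue field $k$. There is a non-invariant Dedekind domain between $V[X]$ and $K[X]$ if and only if $k$ has characteristic $p>0$ and $[k:k^p]=\infty$. In this case there is such a domain which is a PID.
\end{itemize}
\end{Cor}
\begin{proof}
Theorem \ref{existence} gives all the existence statements, and Corollary \ref{positive} gives the rest of i).

For the rest of ii), let $A$ be a non-invariant Dedekind domain between $V[X]$ and $K[X]$. Then $A\neq K[X]$, so $A\cap K=V$, and $A=\Int_K(\alpha,O)$ by Proposition \ref{representation}. By Theorem \ref{classification} and Remark \ref{intrinsic}, $O$ is thick over $V$. We conclude by Proposition \ref{prank}.
\end{proof}

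We finish with the rings of the Introduction.

\begin{Ex}\label{example}
Let $V=\Z[t_1,t_2,\ldots]_{(3)}$ and $p=\pi=3$, and let $A_N$ be as in \eqref{intro example}. Lemma \ref{tower} does not involve $t_0$, so it applies to $C=V[u_1,u_2,\ldots]$, and
$$A_N=C\oplus CX\cong C[X]/(X^2+1-3^Nu_1).$$
The residue field of $\hC$ is purely transcendental over $\F_3$, so it contains no square root of $-1$. Hence $O=\hC[\theta]$, with $\theta^2=-1$, is a complete DVR with uniformizer $3$. It is thick, since \eqref{deformation} extends by $\theta\mapsto\theta$.

For every $N\geq1$, Hensel's lemma gives $\alpha_N\in\theta+3O$ with $\alpha_N^2+1=3^Nu$. Then $O=\hC\oplus\hC\alpha_N$, so $X\mapsto\alpha_N$ identifies $O$ with the $3$-adic completion of $A_N$. It follows that $\alpha_N$ is a generator and $A_N=\Int_K(\alpha_N,O)$. Since $E^\times=K^\times O^\times$, each $A_N$ is a PID by Proposition \ref{representation}, and the rings $A_N[T]$ are all isomorphic by Theorem \ref{stable iso}.

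The elements $X^\varepsilon\prod_iu_i^{a_i}$, with $\varepsilon\in\{0,1\}$ and $0\leq a_i<3$, form a $V$-basis of $A_N$ and have distinct degrees in $X$. Those of degree at most $2$ are $1$, $X$ and $(X^2+1)/3^N$. Therefore $J_1(A_N)=V$, $J_2(A_N)=3^{-N}V$ and $\lambda_2(A_N)=N$. By Lemma \ref{invariant}, $A_N\not\cong A_M$ whenever $N\neq M$.
\end{Ex}

\end{document}
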